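\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{eg}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem*{notation}{Notation}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
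\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\dlog}{dlog}

\title[General hyperplane sections in large characteristic]{General hyperplane sections of log canonical varieties in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, once the characteristic exceeds a bound depending only on $N$, general hyperplane sections of log canonical (resp.~klt) subvarieties of $\PP^N$ are log canonical (resp.~klt). The degree and the Gorenstein index are arbitrary, and resolution of singularities in positive characteristic is not assumed. The main step shows that, in large characteristic, log canonical singularities of bounded dimension and multiplicity with separable residue field are geometrically log canonical.
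\end{abstract}

\maketitle

\section{Introduction}

In characteristic zero, cutting by a general hyperplane preserves the singularities of the minimal model program: one pulls the hyperplanes back to a log resolution and applies Bertini's theorem there (\cite{Rei}). Neither step is available in positive characteristic. Resolutions are not known to exist beyond dimension three, and the general member of a base point free linear system may be singular. The following is the log canonical and klt part of a question of Sato (\cite[Question 1.1]{Sat}, see also \cite[Remark 5.13]{Tan}).

\begin{question}\label{Q}
Suppose that $X\subseteq\PP^N_k$ is log canonical (resp.~klt), where $k$ is algebraically closed of characteristic $p>0$. Is a general hyperplane section of $X$ log canonical (resp.~klt)?
\end{question}

For threefolds, Sato and Takagi \cite{ST} answered the klt case for $p>5$, and Sato \cite{Sat} answered both cases for $p>3$. These results rest on the classification of surface singularities. In higher dimension, Schwede and Zhang \cite{SZ} proved Bertini theorems for $F$-pure and strongly $F$-regular singularities, but log canonical varieties need not be $F$-pure however large $p$ is. Tanaka \cite{Tan} treated the generic hyperplane section, which is defined over an imperfect field. In the negative direction, Polstra and Simpson \cite{PS} showed that Bertini's theorem fails for $F$-rational singularities.

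We answer Question \ref{Q} in every dimension, for all but finitely many $p$ for each $N$.

\begin{thmA}[Corollary \ref{bertini}]
Let $N$ be a positive integer and let $I\subseteq(0,1]\cap\Q$ satisfy the descending chain condition. There is a constant $p_0(N,I)$ with the following property. Let $X\subseteq\PP^N_k$ be a normal quasi-projective variety over an algebraically closed field of characteristic $p>p_0(N,I)$, and let $\Delta$ be a divisor with coefficients in $I$. If $(X,\Delta)$ is log canonical (resp.~klt), then so is $(H,\Delta|_H)$ for a general hyperplane section $H$.
\end{thmA}

If the degrees of $X$ and $\Delta$ were bounded, this would follow by spreading out log resolutions from characteristic zero. Here the singularities do not form a bounded family, they need not be isolated or Cohen--Macaulay, and the index of $K_X+\Delta$ is unbounded.

In fact the bound depends only on $I$ and on the dimension and the multiplicities of $X$. Moreover, $X$ has a finite stratification such that \emph{every} normal Cartier divisor transverse to the strata satisfies the conclusion (Theorem \ref{strat}). The dimension alone is not enough: in every positive characteristic there is a log canonical fourfold whose general hyperplane section is not log canonical (Example \ref{fourfold}).

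Like \cite{Sat}, which follows \cite{CGM}, we approach the problem through singularities over imperfect fields. The next theorem is a version of \cite[Section 4]{Sat} in arbitrary dimension.

\begin{thmB}[Corollary \ref{geometric}]
Given $n$, $e$ and $I$ as above, the following holds for all large $p$. Let $(X,\Delta)$ be an $n$-dimensional geometrically normal pair over an $F$-finite field of characteristic $p$, with coefficients in $I$. Let $o\in X$ be a closed point of multiplicity at most $e$ with separable residue field. If $(X,\Delta)$ is log canonical at $o$, then it is geometrically log canonical at $o$.
\end{thmB}

The proofs have two parts. First, the Cartier operator shows that a single complete exceptional divisor can certify log canonicity (Proposition \ref{criterion}). This is a form of inversion of adjunction (cf.~\cite{Kaw}), and it takes the place of a resolution. Second, we find such a divisor by resolving a characteristic zero limit of a sequence of potential counterexamples. Limits of this kind come from \cite{dFM,dFEM}, and their use across characteristics from \cite{Sch}. Our limit is usually reducible, and only part of its resolution returns to characteristic $p$. The main work is to select the right component.

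Our bounds are not effective. We do not treat canonical or terminal singularities, and we do not decide whether the bound in the klt case can depend on the dimension alone.

\begin{notation}
A \emph{pair} $(X,\Gamma)$ consists of a normal variety $X$ over a field and an effective $\Q$-divisor $\Gamma$ such that $K_X+\Gamma$ is $\Q$-Cartier. We abbreviate log canonical to lc. A divisor on a smooth variety is \emph{geometrically SNC} if it is SNC and its strata are smooth over the ground field. The set $I\subseteq(0,1]\cap\Q$ always satisfies the descending chain condition (DCC).
\end{notation}

\section{Preliminaries}

\subsection{Log discrepancies and the Cartier operator}

We identify a prime divisor $E$ over $X$ with the valuation $\ord_E$, and write $A_{X,\Gamma}(E)$ for its log discrepancy. A pair is lc (resp.~klt) at a point if $A_{X,\Gamma}(E)\ge0$ (resp.~$>0$) for every $E$ whose center contains that point. For a birational morphism $U\to X$ from a normal variety, not necessarily proper, $K_U+\Gamma_U$ denotes the pullback of $K_X+\Gamma$. When $X$ is geometrically normal, we regard a local generator $\sigma$ of $\sO_X(r(K_X+\Gamma))$ as a rational $r$-canonical form. On a smooth $U$ its divisor is $-r\Gamma_U$.

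Let $v$ be a divisor centered at a closed point $o$, and let $w$ be a divisor whose center contains $o$. Then there is a constant $c$ with
\begin{equation}\label{izumi}
w(f)\le c\,v(f)\qquad\text{for all } f\in\sO_{X,o}.
\end{equation}
Indeed, let $\zeta$ be the generic point of the center of $w$. By \cite{Ree1,Ree2}, $w(f)$ and the multiplicity of $\sO_{X,\zeta}/(f)$ are bounded by constant multiples of each other. The same holds for $v$ at $o$, and multiplicity is upper semicontinuous.

Suppose that the ground field $k$ is algebraically closed of characteristic $p$, and let $v=\ord_E$. Choose a uniformizer $s$ and units $t_2,\dots,t_n$ of the valuation ring whose residues form a $p$-basis of $k(E)$. We call
\[
\xi=\dlog s\wedge\dlog t_2\wedge\dots\wedge\dlog t_n
\]
a \emph{log form} of $v$. We have $A_{X,\Gamma}(v)=v(\sigma/\xi^r)/r$. Write $\ini(f)$ for the initial form of $f$ in $\operatorname{gr}_vk(X)=k(E)[s^{\pm1}]$.

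Let $q$ be a power of $p$. The monomials in $s,t_2,\dots,t_n$ with exponents in $[0,q)$ form a basis of $k(X)$ over $k(X)^q$, and their initial forms are a basis of $k(E)[s^{\pm1}]$ over its subring of $q$-th powers. If $f_0^q$ is the coefficient of the monomial $1$ in $f$, then the iterated Cartier operator $C_q$ satisfies $C_q(f\xi)=f_0\xi$. It follows that
\begin{equation}\label{cartier}
v(f_0)\ge v(f)/q,\qquad\text{and}\qquad \ini(f_0)=g\ \text{ whenever }\ \ini(f)=g^q.
\end{equation}

\subsection{Limits and reductions}

Fix a nonprincipal ultrafilter on the natural numbers. Limits and the words ``almost all $i$'' refer to it. In particular, a choice among finitely many possibilities is the same for almost all $i$. The constants in the notation $O(\cdot)$ are independent of $i$.

Let $K_i$ be separably closed fields of characteristic $p_i\to\infty$. Their ultraproduct $\KK$ is algebraically closed of characteristic zero. Power series $f_i$ over $K_i$ have a \emph{limit} over $\KK$, formed coefficient by coefficient. Limits respect sums and products, and the limit is nonzero if the orders of the $f_i$ are bounded.

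Conversely, an object of finite type over $\KK$ is defined over a finitely generated subring. Representing the generators of this subring by sequences gives objects over $K_i$ for almost all $i$, which we call its \emph{reductions}. Constructible properties, such as smoothness, geometric irreducibility, transversality and very ampleness, pass to almost all reductions. So do projectivity, intersection numbers and bases of cohomology groups.

\section{Lemmata on singularities and curves}

\subsection{A criterion for log canonicity}

\begin{defn}
Let $(X,\Gamma)$ be a pair and $o\in X$ a closed point. A \emph{complete lc place} over $o$ consists of a birational morphism $U\to X$ from a smooth variety and a projective prime divisor $E\subseteq U$ mapping to $o$, such that $\Gamma_U$ has geometrically SNC support, all its coefficients are at most $1$, and the coefficient of $E$ is $1$.
\end{defn}

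The morphism $U\to X$ is not required to be proper. We will show that a complete lc place nevertheless controls all divisors near $o$, and we need this with an error term. The comparison of $p^{-1}$-linear maps with discrepancies goes back to \cite{HW}; see \cite{Can} for a valuative account.

\begin{prop}\label{criterion}
Let $(X,\Gamma)$ be a pair over an algebraically closed field $k$ of characteristic $p>0$. Let $U\to X$ be a birational morphism from a smooth variety, and let $E\subseteq U$ be a smooth projective prime divisor mapping to a closed point $o$. Suppose that $\Gamma_U=E+\Gamma'$ with $E\not\subseteq\Supp\Gamma'$, and that
\[
\Gamma'|_E\le(1+\eta)\Theta,
\]
where $\Theta$ is a reduced SNC divisor on $E$ and $0\le\eta<1$. Let $d$ be the integer defined after \eqref{choice2} below. If $w$ is a divisor over $X$ with $0\le w\le c\ord_E$ on $\sO_{X,o}$, then
\[
A_{X,\Gamma}(w)\ge-cd\eta.
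\]
\end{prop}

\begin{proof}
Put $R=\sO_{X,o}$, $v=\ord_E$ and $G=\operatorname{gr}_vR\subseteq k(E)[s^{\pm1}]$. Fix a nonzero section $\nu$ of $\sO_X(-K_X)$ near $o$. We begin with some choices that do not involve $\Gamma$ or $\eta$.

For a log form $\xi$ of $v$ with residue $\bar\xi$ on $E$, let $Z_\xi$ be the positive part of $\Theta+\Div\bar\xi$. Using local coordinates adapted to $\Theta$, we can make $Z_\xi$ avoid any given point. Hence, for a sufficiently positive very ample divisor $L\ge\Theta$, the space $H^0(L)\subseteq k(E)$ is spanned by finitely many functions $l_j$ for which there are log forms $\xi_j$ with
\begin{equation}\label{choice1}
\Div l_j+L\ge Z_{\xi_j}.
\end{equation}
Put $\beta_j=\ini(\nu\xi_j)^{-1}$. Every homogeneous element of $k(E)[s^{\pm1}]$ is a quotient of homogeneous elements of $G$. So there is a nonzero homogeneous $g\in G$ such that
\begin{equation}\label{choice2}
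g\,l_jl_{j'}\in G\quad\text{and}\quad g\beta_j\in G\qquad\text{for all } j,j'.
\end{equation}
Let $d=\deg g$ and $\Lambda=gH^0(L)$. Since $1\in H^0(L)$, we have $\Lambda\subseteq G_d$.

Let $\lambda$ be the largest integer such that $\Lambda$ lies in the image of
\[
\{f\in R\mid v(f)\ge d,\ w(f)\ge\lambda\}\longrightarrow G_d.
\]
Then $0\le\lambda\le cd$. We use the Cartier operator to construct new lifts of the elements $gl_j$.

Let $\sigma$ generate $\sO_X(r(K_X+\Gamma))$ at $o$. For a large power $q$ of $p$, write $q-1=rm+m'$ with $0\le m'<r$. Since $\Gamma\ge0$, the product $\chi=\sigma^{-m}\nu^{m'}$ is a section of $\sO_X((1-q)K_X)$ near $o$. Define
\[
\varphi(f)=C_q(f\chi\omega^q)/\omega,
\]
where $\omega$ is any nonzero rational top form. This does not depend on $\omega$. Taking for $\omega$ a generator of $\omega_X$ at each codimension one point shows that $\varphi(R)\subseteq R$. Taking for $\omega$ a log form $\xi_w$ of $w$, we obtain from \eqref{cartier}
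\begin{equation}\label{west}
q\,w(\varphi(f))\ge w(f)-rm\,A_{X,\Gamma}(w)+m'w(\nu\xi_w).
\end{equation}

Since $A_{X,\Gamma}(v)=0$, the element $\alpha_j=\ini(\sigma/\xi_j^r)$ lies in $k(E)$, and
\[
\Div\alpha_j=-r(\Gamma'|_E+\Div\bar\xi_j)\ge-r(\eta L+Z_{\xi_j}).
\]
Put $q'=\lceil\eta q\rceil$. By \eqref{choice1}, $l_j^q\alpha_j^m$ lies in $H^0((q+q')L)$, which equals $H^0(L)^{q+q'}$ for large $q$. By \eqref{choice2},
\[
(gl_j)^q\alpha_j^m\beta_j^{m'}\in\Lambda^{q-q'-2m'}\bigl(gH^0(L)^2\bigr)^{q'+m'}(g\beta_j)^{m'}\subseteq\Lambda^{q-q'-2r}G.
\]
This element is therefore the initial form of some $f_j\in R$ with $w(f_j)\ge(q-q'-2r)\lambda$. We have $\ini(f_j\chi\xi_j^{q-1})=(gl_j)^q$, so $\ini\varphi(f_j)=gl_j$ by \eqref{cartier}. The maximality of $\lambda$ gives $\lambda\ge\min_jw(\varphi(f_j))$. Letting $q\to\infty$ in \eqref{west}, we get $\lambda\ge(1-\eta)\lambda-A_{X,\Gamma}(w)$. Thus $A_{X,\Gamma}(w)\ge-\eta\lambda\ge-cd\eta$.
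\end{proof}

\begin{cor}\label{place}
A pair over an algebraically closed field of positive characteristic that has a complete lc place over $o$ is lc at $o$.
\end{cor}

\begin{proof}
Combine \eqref{izumi} with the case $\eta=0$ of Proposition \ref{criterion}.
\end{proof}

\subsection{Projection to a hypersurface}

Part (1) of the next lemma is an analogue of the bound of \cite{HuW} for $F$-pure rings. The global generation argument is that of \cite{Kee}. We write $x=(x_1,\dots,x_n)$ and $dx=dx_1\wedge\dots\wedge dx_n$.

\begin{lem}\label{projection}
Let $K$ be a separably closed $F$-finite field of characteristic $p$. Let $(X,\Delta)$ be an affine geometrically normal pair of dimension $n$ over $K$ with coefficients in $I$, and suppose that it is lc at a rational point $o$ of multiplicity $e$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $\sO_{X,o}$ has embedding dimension at most $N$, then $e\le\binom{N+n+1}{N}$.
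\item If $p>e$, there are a finite morphism $x\colon X\to\A^n$, a function $y$ on $X$ and a polynomial $b\in K[x]$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The map $(x,y)$ is the normalization of a hypersurface in $\A^{n+1}$, and $o$ is the only point over the origin. There the hypersurface has a formal equation $g=y^e+c_1y^{e-1}+\dots+c_e$ with $c_j\in K[[x]]$ and $\ord c_j\ge j$.
\item The polynomial $b$ vanishes on $\Supp\Delta$ and is divisible by $\disc g$ in $K[[x]]$.
\item The number $\ord b=\ord b(0,\dots,0,x_n)$ is positive and bounded in terms of $n$, $e$ and $I$.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
In an affine embedding of $X$, let $x_1,\dots,x_n$ be general polynomials of degree two vanishing at $o$. They define a finite morphism and generate a reduction $\fq$ of the maximal ideal $\m$ of $R=\sO_{X,o}$. The other points over the origin lie outside $\Delta$, and the morphism is \'etale at them. The completion $\widehat R$ has rank $e$ over $K[[x]]$.

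Let $Y$ be the normalized blow-up of $\fq\widehat R$, and write $\fq\sO_Y=\sO_Y(H)$. It is finite over the blow-up $P$ of the closed point of $\Spec K[[x]]$. Let $O$ be the completed local ring of $P$ at the generic point of its exceptional divisor. The corresponding semilocal ring $O'$ of $Y$ is free of rank $e$ over $O$, and $\m O'=x_1O'$. We claim that
\begin{equation}\label{span}
x_1^{n+1}O'\subseteq O\cdot R,
\end{equation}
where the right side is the $O$-span of $R$ in $O'$.

Let $B$ be the pullback of $K_X+\Delta$ to $Y$. For $q=p^s$, the trace map
\[
F^s_*\sO_Y(K_Y+\lceil-qB\rceil+qnH)\longrightarrow\sO_Y(K_Y+\lceil-B\rceil+nH)
\]
is surjective in codimension one. As $B\sim_\Q0$, the sheaves $\sO_Y(K_Y+\lceil-qB\rceil)$ fall into finitely many isomorphism classes. The closed fiber of $Y$ has dimension $n-1$. By Serre vanishing, for large $q$ the pushforward of the source to $P$ is $0$-regular, hence globally generated. So the completed stalk of the target along the exceptional divisors is spanned over $O$ by global sections. These sections lie in $\widehat R$, and the stalk contains $x_1^{n+1}O'$ because the pair is lc. This proves \eqref{span}.

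The $O$-module $O\cdot R/x_1^{n+2}O'$ is generated by $\dim_KR/\m^{n+2}$ elements, and its submodule $x_1^{n+1}O'/x_1^{n+2}O'$ needs $e$ generators. Since $O$ is a discrete valuation ring, (1) follows.

Suppose that $p>e$. Then $O'$ is tame over $O$, and $O$ has infinite residue field. So $O'$ is generated as an $O$-algebra by one element, whose discriminant has order less than $e$. By \eqref{span}, some element $\sum o_jf_j$ with $o_j\in O$ and $f_j\in R$ has discriminant of order at most $e+(n+1)e(e-1)$. Some coefficient of the polynomial $\disc(\sum T_jf_j)$ satisfies the same bound, and hence so does the discriminant of a general $K$-linear combination $y$ of the $f_j$. We change $y$ by a constant and by an element of a high power of $\m$, so that it is regular on $X$, vanishes at $o$, and separates the points over the origin. Then (a) holds, with $\ord c_j\ge j$ because $y\in x_1O'$. The discriminant of $y$ over $K[x]$ is $\disc g$ times a unit of $K[[x]]$.

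Let $\sigma$ generate $\sO_X(r(K_X+\Delta))$ at $o$, and put $J=(dx)^r/\sigma$. If $\Ram$ is the ramification divisor of $x$, then near $o$
\begin{equation}\label{J}
\Div J=r(\Ram+\Delta).
\end{equation}
For an exceptional divisor $E$ on $Y$, tameness gives $\ord_E(J)/r=n\ord_E(x_1)-A_{X,\Delta}(E)\le n\ord_E(x_1)$. So the norm of $J$ to $K[[x]]$ has order at most $rne$. Consequently the reduced equation of the image of $\Supp\Delta$ has order at most $ne/\min I$. Let $b$ be the product of this equation, the discriminant of $y$ over $K[x]$, and $x_n$. A general linear change of $x$ gives (c).
\end{proof}

\subsection{Tame covers of discs}

Let $\Omega$ be a complete algebraically closed field with a nontrivial real valuation $\val$ and residue characteristic larger than $e$. Let $M$ be a connected smooth analytic curve over $\Omega$, with a finite map $t$ of degree at most $e$ onto the disc $\val t>\lambda_0$. Assume that this map is \'etale over the annulus $\lambda_0<\val t<\ell$.

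By \cite[Theorem 6.3.5]{Ber}, the preimage of this annulus is a disjoint union of annuli, which we call the \emph{ends} of $M$. An end $\beta$ has a coordinate $z$ with $z^{\varepsilon_\beta}=t$. For $\lambda_0<\lambda<\ell$, let $v_{\beta,\lambda}$ be its Gauss valuation with $v_{\beta,\lambda}(t)=\lambda$.

\begin{lem}\label{disc}
Let $J$ be an analytic function on $M$ with $\Div J=r(\Ram+\Delta)$, where $\Ram$ is the ramification divisor of $t$ and $\Delta\ge0$ does not meet the ends. Let $a_\beta$ be the slope of $\lambda-v_{\beta,\lambda}(J)/r$ as an affine function of $\lambda/\varepsilon_\beta$. Then there is an integer $\gamma\ge0$ with
\[
\sum_\beta a_\beta=2-2\gamma-\#\{\textup{ends}\}-\deg\Delta.
\]
If $\gamma=0$, $\Delta=0$ and there are exactly two ends $\beta,\beta'$, then
\[
v_{\beta,\lambda}(J)-v_{\beta',\lambda}(J)=r\delta a_\beta\qquad\text{for some }\delta\ge(\ell-\lambda)/e.
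\]
\end{lem}

\begin{proof}
Gluing a disc to each end gives a smooth proper curve, of genus $\gamma$ say. The map $t$ extends to it, with ramification indices $\varepsilon_\beta$ over $\infty$. The Hurwitz formula gives $\deg\Ram=2\gamma-2+\sum(\varepsilon_\beta+1)$. By the Poincar\'e--Lelong formula (\cite{Thu}), the number of zeros of $J$ is the sum of its slopes along the ends, that is, $r\sum(\varepsilon_\beta-a_\beta)$. This proves the first assertion.

In the second case, $M$ is the complement of two disjoint closed discs in $\PP^1$, so it is an open annulus, with a coordinate $Z$. The function $J^{-1}(Z\,dt/dZ)^r$ is invertible on $M$, so its valuation is affine along the skeleton. On both ends $Z\,dt/dZ$ has the same valuation as $t$, because $\varepsilon_\beta$ and $\varepsilon_{\beta'}$ are units. Hence the slope in the direction from $\beta$ to $\beta'$ is $ra_\beta$. Take for $\delta$ the distance between $v_{\beta,\lambda}$ and $v_{\beta',\lambda}$.
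\end{proof}

\section{Geometrically log canonical singularities}

The goal of this section is the following theorem. Its point is that the place is smooth over the possibly imperfect field $K$.

\begin{thm}\label{main}
There is a constant $p_1(n,e,I)$ with the following property. Let $K$ be a separably closed $F$-finite field of characteristic $p>p_1(n,e,I)$. Let $(X,\Delta)$ be a geometrically normal pair over $K$ with $1\le\dim X\le n$ and coefficients in $I$. Suppose that it is lc at a rational point $o$ of multiplicity at most $e$. Then, after shrinking $X$ around $o$, there are a nonzero function $h$ vanishing at $o$ and a rational number $c\ge0$ such that $(X,\Delta+c\Div h)$ has a complete lc place over $o$.
\end{thm}

This is clear for curves. Suppose that it fails, and take counterexamples $o_i\in(X_i,\Delta_i)$ over fields $K_i$ of characteristic $p_i\to\infty$. We may assume that they all have the same dimension $n\ge2$ and the same multiplicity $e$. Let $g_i$, $b_i$, $r_i$ and $J_i$ be as in Lemma \ref{projection} and \eqref{J}.

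\subsection{The limit and its resolution}

Let $g$ and $b$ be the limits of the $g_i$ and the $b_i$. Then $b(0,\dots,0,x_n)\ne0$, and $\disc g$ divides $b$. So the hypersurface
\[
X_\infty=V(g)\subseteq T=\Spec\KK[[x,y]]
\]
is reduced, finite over $S=\Spec\KK[[x]]$, and \'etale over $S\setminus V(b)$. Put $\m=(x,y)$ and $\fq=(x)$.

By \cite{Hir,Tem}, there is a composition $W\to T$ of blow-ups centered over $V(b)$ such that $W$ is regular, $\m\sO_W$ is invertible, and the strict transform $Y$ of $X_\infty$ is regular and forms an SNC divisor together with the preimage of $V(b)$. The scheme $Y$ may be disconnected. Since $y$ is integral over $\fq$, we have $\fq\sO_Y=\m\sO_Y$.

Let $\Sigma\subseteq Y$ be the support of $\Div b$. A component of $\Sigma$ is \emph{vertical} if it maps to the closed point, and \emph{horizontal} otherwise. The vertical components are smooth projective varieties over $\KK$, and their union is the closed fiber. A \emph{toroidal model} is a scheme obtained from $Y$ by successively blowing up strata of $\Sigma$ and of its preimages. We use the same terms on toroidal models.

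Let $v$ be a real valuation of the function field of a component of $Y$, centered in the closed fiber. We write $v(D)$ for its value on a local equation of a divisor $D$. We say that valuations $v_i$ of $K_i(X_i)/K_i$ \emph{converge} to $v$ if they take values in one discrete subgroup of $\Q$, and $v_i(f_i)\to v(f)$ for every $f\in\KK[x,y]$ with reductions $f_i$.

\begin{lem}\label{transfer}
Let $U$ be the complement of the horizontal components in a toroidal model. For almost all $i$ there is a smooth $K_i$-variety $U_i$, with a birational morphism to $X_i$, such that the following hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Each infinitesimal neighborhood of the closed fiber of $U$, together with the functions $x,y$, reduces to the corresponding neighborhood of the fiber of $U_i$ over $o_i$. In particular, each vertical component $V$ gives a prime divisor $V_i\subseteq U_i$.
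\item If the $v_i$ converge to a valuation $v$ centered in $U$, then for almost all $i$ the center of $v_i$ lies in $U_i$, and $v_i(V_i)=v(V)$ for every vertical $V$.
\end{enumerate}
\end{lem}

\begin{proof}
Blowing up the same centers in $W$, we may assume that the model is $Y$. Write $W=\Bl_{\mathfrak a}T$ with $V(\mathfrak a)\subseteq V(b)$. Let $W^\circ\subseteq W$ be the complement of the horizontal components of $\Div b$, so that $U=Y\cap W^\circ$. On $W^\circ$ the ideal $\mathfrak a\sO$ is cosupported in the closed fiber, so it contains $\m^l\sO$ for some $l$. Put $\mathfrak b=\mathfrak a+\m^l$. Then $W^\circ$ maps to the open part of $\Bl_{\mathfrak b}T$ where $\mathfrak a\sO=\mathfrak b\sO$, and this part maps back to $W$. Hence $W^\circ$ is open in $\Bl_{\mathfrak b}T$.

The ideal $\mathfrak b$ is generated by polynomials. So there is a smooth open subset $B$ of the blow-up of $\A^{n+1}_\KK$ along an $\m$-primary ideal, which has the same infinitesimal neighborhoods of the fiber over the origin as $W^\circ$. Let $B_i$ be its reductions. Locally along this fiber, $g$ is a monomial in the exceptional divisors times an equation $g'$ of $U$. Therefore $g_i$ is the same monomial times a function that is the reduction of $g'$ modulo any prescribed power of $\m$. Thus the strict transform in $B_i$ of the hypersurface of Lemma \ref{projection} is smooth along the fiber over the origin. Let $U_i$ be a smooth neighborhood of this fiber in it. It maps to the normalization $X_i$, and (1) holds.

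For (2), choose a principal affine open subset of $B$ containing the center of $v$, on which the vertical components are cut out by single equations. That the center lies in this subset is expressed by finitely many equalities and weak inequalities between values of polynomials. By discreteness, $v_i(f_i)=v(f)$ for almost all $i$ whenever $v(f)<\infty$. Both assertions follow.
\end{proof}

For almost all $i$, the valuation $V_i$ does not depend on the model, because a further blow-up of strata is an isomorphism at the generic point of $V$. By (1), after shrinking $U_i$ around the fiber over $o_i$, the divisors of $b_i$ and of $dx$ are supported in that fiber. They have the same coefficients as $\Div b$ and the relative canonical divisor $K_{U/S}$. Near $o_i$ the function $J_i$ divides a power of $b_i$, so $\Div J_i$ is supported in that fiber as well.

Given a vertical component $V$, we can blow up its intersections with the horizontal components one after another. This does not change $V$, and afterwards $V\subseteq U$, so that $V_i$ is projective. We call this \emph{isolating} $V$.

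\subsection{Log discrepancies}

Horizontal components have no counterpart over $X_i$. We can nevertheless assign log discrepancies to them.

\begin{lem}\label{linear}
There are $\Q$-divisors $\Psi_i$ on $Y$, supported on $\Sigma$, such that each of the following holds for almost all $i$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\ord_{V_i}(J_i)=r_i\ord_V(\Psi_i)$, for any given vertical component $V$ of a toroidal model.
\item $v_i(J_i)=r_i\,v(\Psi_i)$, for any given sequence $v_i$ converging to $v$.
\item $\Psi_i$ is numerically trivial over $X_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\psi_i(V)=\ord_{V_i}(J_i)/r_i$. Let $\gamma$ be a complete curve in the closed fiber of the open subset $U$ of a toroidal model. Intersecting $\Div J_i$ with the reduction of $\gamma$ gives
\begin{equation}\label{degree}
\sum_V\psi_i(V)(V\cdot\gamma)=0.
\end{equation}

Let $Z$ be a stratum of $\Sigma$ in the closed fiber, and consider its cone of monomial valuations. The vertical divisors in this cone are the primitive lattice vectors with positive weight on some vertical component. Finitely many of them lie in a full-dimensional rational convex subcone $\tau$ all of whose nonzero vectors have such a positive weight. By \cite{DP}, there is a toroidal model in whose fan $\tau$ is a union of cones. Each interior wall of $\tau$ gives a complete toric curve in $U$ over a general point of $Z$. For this curve, \eqref{degree} says that $\psi_i$ is linear across the wall. Hence $\psi_i$ is linear on $\tau$, and enlarging $\tau$ does not change the linear form for almost all $i$.

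This linear form assigns a coefficient to each component $D\supseteq Z$ of $\Sigma$. The coefficient is unchanged if $Z$ is replaced by a smaller stratum. The closed fiber of $D$ is connected, since $D$ is irreducible and proper over a complete local ring. So the coefficient depends only on $D$. This defines $\Psi_i$ and proves (1).

For (2), choose $\tau$ to contain the vector $(v(D))_D$. Then the center of $v$ lies in $U$, and Lemma \ref{transfer} (2) applies. For (3), isolate a vertical component $E$, and apply (1) and \eqref{degree} to finitely many curves whose classes span $N_1(E)$.
\end{proof}

For a component $D$ of $\Sigma$, put
\[
\kappa(D)=1+\ord_DK_{Y/S},\qquad a_i(D)=\kappa(D)-\ord_D\Psi_i.
\]
For a valuation $v$ centered in the closed fiber, put
\[
\kappa(v)=\sum_D\kappa(D)v(D),\qquad a_i(v)=\sum_Da_i(D)v(D),\qquad \rho_i(v)=\frac{a_i(v)}{v(\fq)}.
\]
If $V$ is a vertical component of a toroidal model, then for almost all $i$
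\begin{equation}\label{logdisc}
0\le A_{X_i,\Delta_i}(V_i)=a_i(V)\le\kappa(V).
\end{equation}
A horizontal $D$ meets some vertical $E$. Apply \eqref{logdisc} to the monomial valuations with weights $(1,j)$ on $(E,D)$ for $j=0,1,2,\dots$. It follows that the sequence $a_i(D)$ is bounded and that
\[
a_\infty(D):=\lim a_i(D)\ge0.
\]
The same clearly holds for vertical components.

\begin{constr}\label{constr}
Let $V$ be a vertical component of a toroidal model $Y'$ whose horizontal components are the strict transforms of those of $Y$. Isolate $V$. Let $h$ be a product of $m\ge\kappa(V)$ general linear forms in $x$ over $\KK$, with reductions $h_i$, and put
\[
c_i=\rho_i(V)/m\in[0,1],\qquad \Gamma_i=\Delta_i+c_i\Div h_i.
\]
By Bertini's theorem over $\KK$, the strict transforms of the linear forms are SNC with the preimage of $\Sigma$ along $V$. So $(\Gamma_i)_{U_i}$ has geometrically SNC support near the projective divisor $V_i$. By \eqref{logdisc}, $A_{X_i,\Gamma_i}(V_i)=0$. The other components that meet $V_i$ have the following log discrepancies:
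\begin{itemize}
\item $1-c_i$, for the strict transforms of the linear forms;
\item $(\rho_i(E)-\rho_i(V))\ord_E\fq$, for the vertical $E\subseteq Y'$ meeting $V$;
\item $a_i(D)$, for the blow-up of $V\cap D$, where $D\subseteq Y'$ is horizontal.
\end{itemize}
\end{constr}

If $V$ minimizes $\rho_i$, only the numbers of the third kind can be negative. They have nonnegative limits, but their denominators are unbounded, so this does not make them nonnegative. We must find a connected component of $Y$ on which they are.

\subsection{Passing between components}

Call a component of $\Sigma$ \emph{non-exceptional} if it maps onto a divisor of $X_\infty$.

\begin{lem}\label{crossing}
Let $D$ be a non-exceptional component with $a_i(D)<a_\infty(D)$ for almost all $i$, and let $E$ be a vertical component meeting $D$. Then $a_\infty(D)=0$. Moreover, there are a valuation $v'$ centered in the closed fiber of $Y$, independent of $i$, and numbers $N_i\to\infty$ such that, for almost all $i$,
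\[
\rho_i(v')\le\rho_i(E)+N_i\,a_i(D).
\]
\end{lem}

\begin{proof}
We regard each $X_i$ as a curve over the space with coordinates $x'=(x_1,\dots,x_{n-1})$.

\textbf{Step 1: the ground fields.} Let $P$ be a component of $D\cap E$. Since $b(0,\dots,0,x_n)\ne0$, the divisor $D$ is generically finite over $\Spec\KK[[x']]$. So the valuation $\ord_P$ on $D$ restricts to a multiple $u$ of a divisorial valuation of $\KK[[x']]$ centered at the closed point. Such a valuation is extracted by blow-ups over the closed point, so it has reductions $u_i$ on $K_i(x')$.

Let $\Omega_i$ be the completed algebraic closure of $(K_i(x'),u_i)$. Let $\Omega$ be the ring of sequences in $\prod\Omega_i$ whose valuations are bounded below, modulo those whose valuations tend to $\infty$. It is a complete algebraically closed valued field containing $(\KK[[x']],u)$. Embed the function field of $D$ in $\Omega$ compatibly with $\ord_P$, and let $\alpha$ be the image of $x_n$.

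\textbf{Step 2: the branches of the limit.} Consider the Puiseux branches
\[
x_n=\alpha+z^{\varepsilon_\beta},\qquad y=y_\beta(z)
\]
of the curve $g=0$ over $\Omega$. Each branch $\beta$ lifts to $Y$, and sends $z=0$ to the generic point of a non-exceptional component $D_\beta$ with $\kappa(D_\beta)=\varepsilon_\beta$. For large rational $\lambda$, let $v_{\beta,\lambda}$ be the valuation on $Y$ induced by the Gauss valuation with $v_{\beta,\lambda}(z)=\lambda/\varepsilon_\beta$.

For large $\lambda$, any finitely many given functions are dominated by their lowest terms in $z$. Apply this to the generators of an affine chart and to local equations of the components of $\Sigma$. We find that the center of $v_{\beta,\lambda}$ is constant for large $\lambda$, that $v_{\beta,\lambda}(D_\beta)-\lambda/\varepsilon_\beta$ is constant, and that $v_{\beta,\lambda}(D')$ is constant for $D'\ne D_\beta$.

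Let $\beta_0$ be the branch given by our embedding, so that $D_{\beta_0}=D$. For large $\lambda$, the valuation $v_{\beta_0,\lambda}$ is centered at the generic point of $P$, and it takes the value $1$ on $E$. The residue field at $P$ maps into that of $\Omega$. The equations of $E$ and $D$ have leading terms of degrees $0$ and $1$ in $z$. Hence monomials in these equations with equal value have linearly independent leading terms, and $v_{\beta_0,\lambda}$ is a monomial valuation.

\textbf{Step 3: the curves in characteristic $p_i$.} By Weierstrass preparation, the zeros of $b_i$ in the disc $\val x_n>0$ converge to those of $b$. So there are a rational $\lambda_0>0$, elements $\alpha_i\in\Omega_i$ of bounded degree over the completion of $K_i(x')$ that represent $\alpha$, and numbers $\ell_i\to\infty$, such that $b_i$ has no zero on the annulus
\[
\lambda_0<\val(x_n-\alpha_i)<\ell_i.
\]
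Let $M_i$ be the part of the analytic curve $X_i\times_{\A^{n-1}}\Omega_i$ where $\val(x_n-\alpha_i)>\lambda_0$ and $\val y>0$. It is a cover of degree $e$ of a disc, \'etale where $b_i\ne0$. It is also smooth at the zeros of $b_i$. Indeed, over the completion of $K_i(x')$, which is a separable extension, the curve is regular and these points have degree at most $e\ord b<p_i$.

On each end of $M_i$, the function $y$ is a Laurent series $\sum y_{ij}z^j$, where $z^\varepsilon=x_n-\alpha_i$. We have $\val y_{ij}+j\lambda/\varepsilon\ge0$ for all $\lambda\in(\lambda_0,\ell_i)$. Fix $\lambda>\lambda_0$. For the Gauss valuation at $\lambda$, the terms with $j<0$ tend to zero uniformly as $i\to\infty$, and the terms with $j$ large are small uniformly in $i$. So these series converge to power series over $\Omega$. With their conjugates, the limits are all the roots of $g$, and they are distinct because $\disc g\neq0$.

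Thus the ends of $M_i$ correspond to the branches $\beta$, with the same indices $\varepsilon_\beta$. For fixed rational $\lambda$, the Gauss valuations of the end $\beta$ have bounded denominators on $K_i(X_i)$, so they converge to $v_{\beta,\lambda}$. Apply Lemma \ref{linear} (2) for two large values of $\lambda$. By Step 2, the number $a_\beta$ that Lemma \ref{disc} attaches to $J_i$ is
\[
a_\beta=\varepsilon_\beta-\ord_{D_\beta}\Psi_i=a_i(D_\beta).
\]

\textbf{Step 4: conclusion.} Apply Lemma \ref{disc} to the connected component $M$ of $M_i$ that contains the end $\beta_0$. It gives
\[
\sum_{\beta\subseteq M}a_i(D_\beta)=2-2\gamma-\#\{\text{ends of }M\}-\deg\Delta_i|_M.
\]
The left side has a nonnegative limit, and $\deg\Delta_i|_M$ is a finite sum of elements of $I$. So for almost all $i$ we have $\gamma=0$, and either there is one end, or there are two ends and $\Delta_i|_M=0$.

If there is one end, then $1-a_i(D)$ is a finite sum of elements of $I$. These sums satisfy the DCC, so they cannot converge strictly from above. This contradicts $a_i(D)<a_\infty(D)$. Hence there are two ends $\beta_0$ and $\beta'$, and $a_i(D)+a_i(D_{\beta'})=0$. In particular $a_\infty(D)=0$.

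Fix a large rational $\lambda$, and put $v=v_{\beta_0,\lambda}$ and $v'=v_{\beta',\lambda}$. They have the same restriction to $S$, which is divisorial. In particular $v'(\fq)=v(\fq)=\ord_E\fq$. By the Hurwitz formula in characteristic zero, the log discrepancy of this restriction over $S$ equals both $\kappa(v)+A_{Y,\Sigma}(v)$ and $\kappa(v')+A_{Y,\Sigma}(v')$. As $v$ is monomial, $A_{Y,\Sigma}(v)=0$, and so $\kappa(v')\le\kappa(v)$. By Lemmas \ref{disc} and \ref{linear} (2), $v(\Psi_i)-v'(\Psi_i)=\delta_ia_i(D)$ with $\delta_i\to\infty$. Therefore
\[
a_i(v')\le a_i(v)+\delta_ia_i(D)=a_i(E)+(v(D)+\delta_i)\,a_i(D).
\]
Dividing by $\ord_E\fq$ finishes the proof.
\end{proof}

\subsection{Choice of a component}

For a connected component $C$ of $Y$, let $\rho_i(C)$ be the minimum of $\rho_i(E)$ over the vertical components $E\subseteq C$. Let $\eta_i(C)$ be the maximum of $0$ and the numbers $a_\infty(D)-a_i(D)$ for non-exceptional $D\subseteq C$. Then $\eta_i(C)\to0$.

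The divisor $\sum_{D\subseteq C}(a_i(D)-a_\infty(D))D+\eta_i(C)\Div b$ on $C$ is numerically trivial by Lemma \ref{linear} (3), and its non-exceptional coefficients are nonnegative. By the negativity lemma (\cite[Lemma 3.39]{KM}, whose proof applies to excellent schemes), it is effective. So
\begin{equation}\label{neg}
a_i(D)\ge-\eta_i(C)\ord_Db\qquad\text{for all components } D\subseteq C\text{ of }\Sigma.
\end{equation}
For a valuation $v$ centered in the closed fiber of $C$, this gives
\begin{equation}\label{lower}
\rho_i(v)\ge\rho_i(C)-\eta_i(C)\,v(b)/v(\fq).
\end{equation}

\begin{lem}\label{adjacent}
Suppose that $\eta_i:=\eta_i(C)$ is positive and is attained by $D$, for almost all $i$. Then there is a vertical component $E$ meeting $D$ with $\rho_i(E)\le\rho_i(C)+O(\eta_i)$.
\end{lem}

\begin{proof}
By Lemma \ref{crossing}, $a_i(D)=-\eta_i$. Choose $E$ minimizing $\rho_i$ among the vertical components that meet $D$, and choose $E_0$ attaining $\rho_i(C)$. Let $Y'\to Y$ be the blow-up of a component of $D\cap E$, with exceptional divisor $V$. Then $\rho_i(V)=\rho_i(E)-\eta_i/\ord_E\fq$.

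Apply Construction \ref{constr} to $V$. Every other vertical component of $Y'$ meeting $V$ comes from one that meets $D$, so it contributes a nonnegative log discrepancy. The horizontal ones contribute at least $-O(\eta_i)$ by \eqref{neg}. So Proposition \ref{criterion} applies to $(X_i,\Gamma_i)$ and $V_i$ over the algebraic closure of $K_i$, with $\eta=O(\eta_i)$ and with $\Theta$ the reduction of a fixed SNC divisor on $V$. We take $w=(E_0)_i$, and check that the constants $d$ and $c$ can be chosen independently of $i$.

For $d$, take $\nu=b_i/dx$. This is a regular section near $o_i$, because the ramification is tame and is contained in $\Div b_i$. The graded field of $\ord_V$ consists of quotients of initial forms of polynomials in $x,y$. So we can make the choices \eqref{choice1} and \eqref{choice2} on $V$ over $\KK$, using $b/dx$, with all the elements in \eqref{choice2} being initial forms of polynomials. These are finitely many conditions on an infinitesimal neighborhood of $V$. By Lemma \ref{transfer} (1), they hold for almost all reductions, with the same $d$.

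For $c$, the closed fiber of $C$ is connected, so it suffices to compare two vertical components $F,F'$ of $Y'$ that meet. Isolate $F$, and let $\gamma$ be the curve class on $F$ cut out by $n-2$ very ample divisors. Let $f$ be regular at $o_i$. Near $F_i$ we have
\[
\Div f=\ord_{F_i}(f)F_i+\ord_{F'_i}(f)F'_i+B,
\]
where $B$ is effective and does not contain $F_i$. Intersecting with the reduction of $\gamma$ gives
\[
\ord_{F'_i}(f)\le\frac{-(F\cdot\gamma)}{(F'\cdot\gamma)}\ord_{F_i}(f),
\]
and this ratio is independent of $i$.

Proposition \ref{criterion} now gives $(\rho_i(E_0)-\rho_i(V))\ord_{E_0}\fq=A_{X_i,\Gamma_i}(w)\ge-O(\eta_i)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C$ be a connected component with $\eta_i(C)>0$ for almost all $i$. By Lemmas \ref{crossing} and \ref{adjacent}, there are a valuation $v_C$, centered on some connected component $C'$, and numbers $N_i\to\infty$ with
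\[
\rho_i(v_C)\le\rho_i(C)-N_i\,\eta_i(C).
\]
Let $\theta$ be a constant larger than all the numbers $v_C(b)/v_C(\fq)$. Among all connected components, choose $C$ minimizing $\rho_i(C)-\theta\eta_i(C)$ for almost all $i$. If $\eta_i(C)>0$ for almost all $i$, then \eqref{lower} gives
\[
\rho_i(C')-\theta\eta_i(C')\le\rho_i(v_C)\le\rho_i(C)-N_i\,\eta_i(C)<\rho_i(C)-\theta\eta_i(C),
\]
which contradicts the choice of $C$. Hence $\eta_i(C)=0$ for almost all $i$. By \eqref{neg}, $a_i(D)\ge0$ for all $D\subseteq C$.

Apply Construction \ref{constr} to a vertical component $V\subseteq C$ attaining $\rho_i(C)$. All the log discrepancies listed there are nonnegative. So $V_i$ is a complete lc place of $(X_i,\Delta_i+c_i\Div h_i)$ for almost all $i$. This contradicts the choice of the $X_i$.
\end{proof}

\begin{cor}\label{geometric}
Let $(X,\Delta)$ be an $n$-dimensional geometrically normal pair with coefficients in $I$ over an $F$-finite field $K$ of characteristic $p>p_1(n,e,I)$. Let $o$ be a closed point of multiplicity at most $e$ with separable residue field. If $(X,\Delta)$ is lc at $o$, then $(X_{\overline K},\Delta_{\overline K})$ is lc at the points over $o$. If $(X,\Delta)$ is klt at $o$, then in addition every divisor centered at one of these points has positive log discrepancy.
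\end{cor}

\begin{proof}
We may assume that $K$ is separably closed. The complete lc place given by Theorem \ref{main} remains one over $\overline K$. So $(X,\Delta+c\Div h)$ is geometrically lc at $o$ by Corollary \ref{place}. In the klt case $c>0$, which gives the last assertion.
\end{proof}

\section{Bertini type theorems}

An effective Cartier divisor $H$ on $X$ is \emph{transverse} to a smooth locally closed subvariety $Z$ if the scheme $H\cap Z$ is empty or smooth of codimension one in $Z$.

\begin{thm}\label{strat}
Let $k$ be algebraically closed of characteristic $p>p_1(n,e,I)$. Let $(X,\Delta)$ be an lc (resp.~klt) pair over $k$ of dimension at most $n$ with coefficients in $I$, such that $X$ has multiplicity at most $e$ at every point. Then $X$ has a finite partition into smooth locally closed subvarieties with the following property: for every effective Cartier divisor $H$ transverse to all of them, $(X,\Delta+H)$ is lc (resp.~plt). If such an $H$ is normal, then $(H,\Delta|_H)$ is lc (resp.~klt).
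\end{thm}

\begin{proof}
The first stratum is the smooth locus of $X\setminus\Supp\Delta$. By Noetherian induction, it suffices to prove the following for each closed subvariety $Z\subsetneq X$. There is a smooth dense open subset $Z^\circ\subseteq Z$ such that, if $H$ is transverse to $Z^\circ$ and the generic point of the center of a divisor $w$ lies in $H\cap Z^\circ$, then $A_{X,\Delta+H}(w)\ge0$ (resp.~$>0$).

We may assume that $X$ is affine and that $d=\dim Z>0$. Let $X\to\A^d$ be a general linear projection. It is generically \'etale on $Z$. Its geometric generic fiber is normal, by Seidenberg's theorem \cite{Sei} and the constructibility of normality of fibers. Let $K$ be the separable closure of $k(\A^d)$. The generic point of $Z$ gives a rational point $o$ of $X\times_{\A^d}K$, to which Theorem \ref{main} applies. We obtain $h$, $c$ and a complete lc place $E\subseteq U$ of $\Gamma=\Delta+c\Div h$. In the klt case $c>0$.

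These data spread out over a variety $T$ that is \'etale over $\A^d$. Our assertion is \'etale local. So we may replace $X$ by an open subset of $X\times_{\A^d}T$ and $Z$ by the section through $o$, and we may shrink $T$. Then $h$ vanishes on $Z$, the morphism $U\to T$ is smooth, and $\Gamma_U$ is relatively SNC with coefficients at most $1$. Moreover, $E$ maps to $Z\cong T$ by a smooth projective morphism. We show that $Z^\circ=Z$ now works.

Let $z\in H\cap Z$ be a closed point. By transversality, there are local Cartier divisors $H_1=H,H_2,\dots,H_d$ whose equations restrict to coordinates on $Z$ at $z$. On $E$ these equations are pulled back from $Z$. Hence the pullback of $\Gamma+\sum H_j$ to $U$ is SNC with coefficients at most $1$ near the fiber $E_z$. This fiber is the intersection of $E$ with the pullbacks of the $H_j$, and all of these divisors have coefficient $1$. Blowing up $E_z$ therefore gives a complete lc place of $(X,\Gamma+\sum H_j)$ over $z$.

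By Corollary \ref{place}, $(X,\Gamma+H)$ is lc at $z$. Choosing $z$ in the center of $w$, we get $A_{X,\Delta+H}(w)\ge c\,w(h)$, and $w(h)>0$. This proves the first assertion.

For the last one, the easy direction of adjunction (see the proof of \cite[Lemma 4.8]{Kol1}) shows that every log discrepancy of $(H,\Delta|_H)$ is the log discrepancy of an exceptional divisor over $(X,\Delta+H)$.
\end{proof}

\begin{cor}\label{bertini}
Theorem A holds with $p_0(N,I)=p_1\bigl(N,\binom{2N+1}{N},I\bigr)$.
\end{cor}

\begin{proof}
By Lemma \ref{projection} (1) and upper semicontinuity, $X$ has multiplicity at most $\binom{2N+1}{N}$ everywhere. A general hyperplane section is normal by \cite{Sei}, and it is transverse to the strata of Theorem \ref{strat} by the classical Bertini theorem.
\end{proof}

We finish by showing that the bound on the multiplicity cannot be dropped from Theorem \ref{strat} in the lc case. Cones over wild elliptic fibrations were used to produce other pathologies in \cite{Kol2,ABP}.

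\begin{eg}\label{fourfold}
Let $k$ be algebraically closed of any characteristic $p>0$. Put $m=2$ if $p$ is odd, and $m=3$ if $p=2$. Let $G=\Z/m\times\Z/p$ act freely on an ordinary elliptic curve $A$ by translations. Let its two factors act on $\A^2=\Spec k[s,u]$ by $s\mapsto\zeta_ms$ and by $u\mapsto u+s^m$. The ring of invariants of $k[s,u]$ is generated by
\[
f_1=s^m,\qquad f_2=u^p-s^{m(p-1)}u.
\]
The quotient $Y=(A\times\A^2)/G$ is a smooth threefold with $K_Y\sim_\Q0$, projective over $\Spec k[f_1,f_2]$. Take a very ample line bundle $L$ on $Y$ whose section ring is generated in degree one, and put
\[
X=\Spec\bigoplus_{j\ge0}H^0(Y,L^j).
\]
The total space $B$ of $L^{-1}$ is a resolution of the normal fourfold $X$. Its exceptional divisor is the zero section $Y$, and $K_B+Y\sim_\Q0$. Hence $X$ is lc.

Embed $X$ in an affine space by $f_1$, $f_2$ and module generators of $H^0(Y,L)$. A general hyperplane section $H$ has the equation $f_2+\lambda f_1-\mu^p+l=0$, where $\lambda,\mu\in k$ and $l\in H^0(Y,L)$ are general. In \'etale local coordinates on $B$, with $Y=\{t=0\}$, its pullback $H_B$ is
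\[
(u-\mu)^p+s^m\bigl(\lambda-s^{m(p-2)}u\bigr)+t\,l=0.
\]
Choose a point with $s=t=0$, $u=\mu$ and $l\ne0$. There $H_B$ is smooth, and $Y|_{H_B}$ has the equation $(u-\mu)^p+s^m\cdot(\text{unit})=0$. The pullback of $K_H$ is $K_{H_B}+Y|_{H_B}$. So the monomial valuation with weights $(p,m)$ on $(s,u-\mu)$ has log discrepancy $p+m-pm<0$ over $H$, and $H$ is not lc.
\end{eg}

\begin{thebibliography}{dFEM}

\bibitem[ABP]{ABP} E.~Arvidsson, F.~Bernasconi and Zs.~Patakfalvi, \emph{On the properness of the moduli space of stable surfaces over $\Z[1/30]$}, arXiv:2302.05651.

\bibitem[Ber]{Ber} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993), 5--161.

\bibitem[Can]{Can} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.

\bibitem[CGM]{CGM} C.~Cumino, S.~Greco and M.~Manaresi, \emph{An axiomatic approach to the second theorem of Bertini}, J. Algebra \textbf{98} (1986), 171--182.

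\bibitem[DP]{DP} C.~De Concini and C.~Procesi, \emph{Complete symmetric varieties II}, Adv. Stud. Pure Math. \textbf{6} (1985), 481--513.

\bibitem[dFEM]{dFEM} T.~de Fernex, L.~Ein and M.~Musta\c{t}\u{a}, \emph{Log canonical thresholds on varieties with bounded singularities}, arXiv:1004.3336.

\bibitem[dFM]{dFM} T.~de Fernex and M.~Musta\c{t}\u{a}, \emph{Limits of log canonical thresholds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 491--515.

\bibitem[HW]{HW} N.~Hara and K.-i.~Watanabe, \emph{$F$-regular and $F$-pure rings vs. log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002), 363--392.

\bibitem[Hir]{Hir} H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. \textbf{79} (1964), 109--326.

\bibitem[HuW]{HuW} C.~Huneke and K.-i.~Watanabe, \emph{Upper bound of multiplicity of $F$-pure rings}, Proc. Amer. Math. Soc. \textbf{143} (2015), 5021--5026.

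\bibitem[Kaw]{Kaw} M.~Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007), 129--133.

\bibitem[Kee]{Kee} D.~Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. \textbf{130} (2008), 1327--1336.

\bibitem[Kol1]{Kol1} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[Kol2]{Kol2} J.~Koll\'ar, \emph{Families of stable $3$-folds in positive characteristic}, arXiv:2206.02674.

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[PS]{PS} T.~Polstra and A.~Simpson, \emph{Bertini's theorem for $F$-rationality is false}, arXiv:2609.18921.

\bibitem[Ree1]{Ree1} D.~Rees, \emph{Degree functions in local rings}, Proc. Cambridge Philos. Soc. \textbf{57} (1961), 1--7.

\bibitem[Ree2]{Ree2} D.~Rees, \emph{Izumi's theorem}, in: Commutative algebra (Berkeley, 1987), Springer, 1989, 407--416.

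\bibitem[Rei]{Rei} M.~Reid, \emph{Canonical $3$-folds}, in: Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers, 1980, 273--310.

\bibitem[Sat]{Sat} K.~Sato, \emph{General hyperplane sections of log canonical threefolds in positive characteristic}, arXiv:2303.14599.

\bibitem[ST]{ST} K.~Sato and S.~Takagi, \emph{General hyperplane sections of threefolds in positive characteristic}, J. Inst. Math. Jussieu \textbf{19} (2020), 647--661.

\bibitem[Sch]{Sch} H.~Schoutens, \emph{Log-terminal singularities and vanishing theorems}, arXiv:math/0303189.

\bibitem[SZ]{SZ} K.~Schwede and W.~Zhang, \emph{Bertini theorems for $F$-singularities}, Proc. Lond. Math. Soc. \textbf{107} (2013), 851--874.

\bibitem[Sei]{Sei} A.~Seidenberg, \emph{The hyperplane sections of normal varieties}, Trans. Amer. Math. Soc. \textbf{69} (1950), 357--386.

\bibitem[Tan]{Tan} H.~Tanaka, \emph{Bertini theorems admitting base changes}, arXiv:2208.00254.

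\bibitem[Tem]{Tem} M.~Temkin, \emph{Functorial desingularization over $\Q$: boundaries and the embedded case}, Israel J. Math. \textbf{224} (2018), 455--504.

\bibitem[Thu]{Thu} A.~Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Universit\'e de Rennes 1, 2005.

\end{thebibliography}

\end{document}
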